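\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\stephead}[1]{\smallskip\noindent\textit{#1}.}
\newcommand{\df}{\textit}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\ML}{ML}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Losing rigidity of hyperbolic cone manifolds just beyond angle $2\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}
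\subjclass[2020]{Primary 57K32; Secondary 20F55, 30F40, 52C25}
\keywords{Cone manifolds, rigidity, Dehn surgery space, Kleinian groups, bending laminations}

\begin{abstract}
Hodgson and Kerckhoff proved that hyperbolic cone structures on a closed $3$-manifold, singular along a link, are locally determined by their cone angles when those angles are at most $2\pi$. We show that this bound is sharp, even for knots. There is a single closed manifold which, for every $\theta$ slightly larger than $2\pi$, contains a knot carrying two non-isometric cone structures of angle $\theta$. The two are joined by a path on which the angle fails to be a local parameter. This disproves the conjecture of Cooper, Hodgson, and Kerckhoff that Dehn surgery coefficients determine hyperbolic structures on a one-cusped manifold. The examples are obtained by moving the walls of an explicit fundamental domain and bending along long curves.
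\end{abstract}

\maketitle

\section{Introduction}
By Mostow rigidity, a closed $3$-manifold has at most one hyperbolic metric up to isometry. Thurston observed that deformations become possible when the metric is allowed to be singular along a link. A \df{hyperbolic cone structure} on a pair $(M,K)$ is a hyperbolic metric on $M\setminus K$ which, near each component of $K$, has the form
\[
 dr^2+\sinh^2 r\,d\phi^2+\cosh^2 r\,dz^2,
\]
where $\phi$ is measured modulo a positive number called the \df{cone angle}. It is natural to ask whether the cone angles account for all of the new freedom. We say that \df{local rigidity} holds at a structure if the angles distinguish all structures in some neighbourhood of it, and that \df{global rigidity} holds if they distinguish all structures on the pair.

Hodgson and Kerckhoff~\cite{hk98} proved local rigidity when all angles are at most $2\pi$, and Kojima~\cite{kojima} proved global rigidity when they are at most $\pi$. Between $\pi$ and $2\pi$ global rigidity is expected but not known; see~\cite{yoshida} and~\cite[\S 2.2]{mwyy}.

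Less is understood above $2\pi$. Local rigidity holds for arbitrary angles if the singular locus has an embedded tube of radius at least $\operatorname{arctanh}(1/\sqrt3)$~\cite{hk08}. In the other direction, Casson found an infinitesimally flexible cone manifold whose singular locus is a graph. Izmestiev~\cite{izmestiev}, who describes that example, doubled infinitesimally flexible polyhedra to obtain non-rigid examples whose singular locus is a link with several components. To our knowledge, two questions have remained open. Is the bound $2\pi$ in the theorem of Hodgson and Kerckhoff optimal for links? Can rigidity fail, at any angle, for a knot?

The aim of this paper is to answer both. Our approach resembles that of Elzenaar~\cite{elzenaar}, who constructs paths of cone manifolds by moving the circles that bound a fundamental domain while keeping the global combinatorics fixed. Like that work, our method makes no use of harmonic deformation theory, so it is still available at angles where that theory gives no information. Our domain is bounded by six circles. After dividing by a symmetry, all but one of the ends of the quotient are uniformised by rigid triangle groups, and the whole deformation is controlled by one complex parameter.

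\subsection{The main result}
\begin{thm}\label{thm:main}
There exist a closed orientable $3$-manifold $M$ and a number $\epsilon>0$ with the following property. For every $\theta\in(2\pi,2\pi+\epsilon)$ there are a null-homologous knot $K\subset M$ and a continuous path $(g_t)_{t\in[0,1]}$ of hyperbolic cone structures on $(M,K)$ such that:
\begin{itemize}
\item $g_0$ and $g_1$ both have cone angle $\theta$;
\item for $t\in(0,1)$, the cone angle of $g_t$ lies in $(2\pi,\theta)$; and
\item the length of $K$ is a strictly increasing function of $t$.
\end{itemize}
In particular, no two of the structures $g_t$ are isometric.
\end{thm}

\begin{cor}\label{cor:rigidity}
Among closed orientable hyperbolic cone $3$-manifolds whose singular locus is a knot:
\begin{enumerate}
\item local rigidity fails at cone angles arbitrarily close to $2\pi$;
\item global rigidity fails at every cone angle in $(2\pi,2\pi+\epsilon)$, and at every sufficiently large cone angle.
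\end{enumerate}
\end{cor}
\begin{proof}
The cone angle of $g_t$ attains its minimum in $(0,1)$, and is not injective on any neighbourhood of a point where it does so. This proves (1), and the first half of (2) is immediate. Since $K$ is null-homologous, there is a $d$-fold cyclic cover of $M$ branched over $K$ for every $d$. The lifts of $g_0$ and $g_1$ have angle $d\theta$ along a knot, and they give this knot different lengths. The intervals $(2\pi d,(2\pi+\epsilon)d)$ cover all sufficiently large real numbers.
\end{proof}

All our angles exceed $2\pi$, so we do not decide global rigidity between $\pi$ and $2\pi$.

In Section~\ref{sec:groups} we construct a Kleinian group and cut from its quotient a compact manifold with concave boundary. The manifold $M$ is its double. In Section~\ref{sec:bending} we deform the group, find a critical point of the length of the curve along which the boundary is bent, and prove Theorem~\ref{thm:main}. The critical point produces a fold in the map which sends a group to its bending lamination. This fold is still present for nearby laminations, and among these are long simple curves with very small weights. That is how the cone angle is brought close to $2\pi$.

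\subsection{Relation to Dehn surgery space}
Let $X$ be a one-cusped hyperbolic $3$-manifold of finite volume, with boundary torus $T$. An incomplete hyperbolic structure on $X$ with Dehn surgery type singularities has a \df{Dehn surgery coefficient}, namely the class in $H_1(T;\R)$ whose complex length is $2\pi i$; see~\cite[\S1]{hk08}. A cone structure with meridian $m$ and angle $\theta$ has coefficient $(2\pi/\theta)m$. The following is one of the conjectures of Cooper, Hodgson, and Kerckhoff~\cite[Chapter~5]{chk} on the global shape of Dehn surgery space.

\begin{conj}\label{conj:chk}
For every such $X$, the map which sends a structure to its Dehn surgery coefficient is a diffeomorphism onto its image.
\end{conj}

\begin{cor}
Conjecture~\ref{conj:chk} is false. The coefficient map need not even be locally injective.
\end{cor}
\begin{proof}
Take $X=M\setminus K$. The complement of the singular link in a closed hyperbolic cone manifold admits a complete hyperbolic metric of finite volume~\cite[Lemma~3.8]{hk05}. The coefficient of $g_t$ depends only on its cone angle, so the proof of Corollary~\ref{cor:rigidity}(1) applies.
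\end{proof}

\subsection{Relation to earlier constructions}
Our six circles are dual to the vertices of Sch\"onhardt's twisted octahedron~\cite{schoenhardt}. The idea of making non-rigid cone manifolds from a truncated hyperbolic version of this polyhedron is Izmestiev's~\cite{izmestiev}, and Ma and Schlenker~\cite{maschlenker} used the same polyhedron to obtain non-rigid circle packings. Gaster~\cite{gaster} found critical points of skinning maps by studying the convex hulls of boundary subgroups in a family with one complex parameter. Following a bending lamination along a locus of real trace is the method of Keen and Series~\cite{ks04}. The new steps here are to transfer the failure of rigidity from one curve to nearby laminations, and to do so in a closed manifold with connected singular locus.

\section{Reflection groups and concave cores}\label{sec:groups}
We write $\Lambda(G)$ and $\Omega(G)$ for the limit set and domain of discontinuity of a discrete group $G$ of isometries of $\HH^3$. The convex hull in $\HH^3$ of a closed set $E\subset\hat\C$ is $\hull(E)$.

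\begin{defn}
For a component $\Delta$ of $\Omega(G)$, put $V(\Delta)=\hull(\overline\Delta)$. A convex cocompact group $G$ is \df{separated} if the sets $V(\Delta)$ are pairwise disjoint. Its \df{concave core} is then
\[
 \Bigl(\HH^3\setminus\bigcup_\Delta \operatorname{int}V(\Delta)\Bigr)\Big/G .
\]
\end{defn}

In our examples each $\Delta$ is one of the two components of a quasi-Fuchsian or Fuchsian subgroup $H$. The set $V(\Delta)$ is then the union of $\hull\Lambda(H)$ with the complementary region facing $\Delta$. Its boundary is the side of $\hull\Lambda(H)$ which faces \emph{away} from $\Delta$. Thus the concave core is obtained from $(\HH^3\cup\Omega(G))/G$ by removing a collar of the boundary.

\subsection{The twisted octahedron}
Give $\R\times\C\times\R$ the Lorentzian form
\[
 \langle(u,w,\zeta),(u',w',\zeta')\rangle=-uu'+\re(w\overline{w'})+\zeta\zeta' .
\]
Convex hulls $\conv$ of vectors will be taken in the affine chart $u=1$, where the unit ball is the Klein model of $\HH^3$. Fix the constants
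\[
 c=\cos\frac{\pi}{9},\qquad r=\sqrt{\frac{2(1+c)}{3}},\qquad
 \kappa=\sqrt3\,r^2,\qquad \omega=e^{2\pi i/3}.
\]
For real $s$ near $0$, put $\alpha=\pi/6+s$ and define $u,h>0$ by
\[
 u^2-h^2=r^2-1,\qquad u^2+h^2=c+r^2\cos\alpha .
\]
For $k\in\Z/3$ set
\[
 a_k=(u,\;r\omega^ke^{-i\alpha/2},\;h),\qquad
 b_k=(u,\;r\omega^ke^{i\alpha/2},\;-h).
\]
These are unit spacelike vectors. Their inner products are
\begin{equation}\label{eq:gram}
\begin{gathered}
 \langle a_k,a_{k+1}\rangle=\langle b_k,b_{k+1}\rangle=\langle a_k,b_k\rangle=-c,\\
 \langle a_k,b_{k+1}\rangle=-p,\qquad \langle a_{k+1},b_k\rangle=-q,
\end{gathered}
\end{equation}
where
\begin{equation}\label{eq:pq}
 p=c+\kappa\cos s,\qquad q=c+\kappa\sin(\pi/6-s).
\end{equation}
Both $p$ and $q$ exceed $1$. We call the nine segments joining pairs with inner product $-c$ the \df{short edges}.

Let $S$ be the set of these six vectors, and let $\Pi\subset\HH^3$ be cut out by the inequalities $\langle\,\cdot\,,v\rangle\le0$ for $v\in S$. The point $(1,0,0)$ is interior to $\Pi$, and any two of the mirrors $v^\perp$ either meet at angle $\pi/9$ or are ultraparallel. By the Poincar\'e polyhedron theorem~\cite[\S IV.H]{maskit}, the six reflections generate a discrete Coxeter group $W$ with fundamental domain $\Pi$.

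For $I\subset S$, let $W_I$ be the subgroup generated by the corresponding reflections, and put
\[
 C_I=\{\xi\in\conv(I):\langle \xi,v\rangle\le0\text{ for all }v\in I\}.
\]
Since the inner products \eqref{eq:gram} are negative,
\begin{equation}\label{eq:miss}
 \langle \xi,v\rangle<0\quad\text{whenever }\xi\in\conv(I)\text{ and }v\in S\setminus I .
\end{equation}

\begin{lem}\label{lem:hull}
If $|I|\ge3$, then $C_I$ is a compact subset of $\Pi$, and $W_I C_I=\hull\Lambda(W_I)$.
\end{lem}
\begin{proof}
Let $\xi=\sum\lambda_vv\in C_I$ with $\lambda_v\ge0$. Then $\langle\xi,\xi\rangle=\sum\lambda_v\langle\xi,v\rangle\le0$. If equality held, the vectors with $\lambda_v>0$ would lie in $\xi^\perp$ and span a degenerate positive semidefinite subspace. This is impossible: one or two elements of $S$ span a non-degenerate subspace, and the sum of any three has squared norm at most $3-6c<0$. Hence $C_I$ is compact in $\HH^3$, and it lies in $\Pi$ by \eqref{eq:miss}.

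Suppose that a face $\conv(J)$ of $\conv(I)$ meets the mirror $v^\perp$. Then $v\in J$ by \eqref{eq:miss}, so the face is orthogonal to the mirror. It follows that the connected set $W_IC_I$ is locally convex, and so convex. As it is closed, invariant, and cocompact, it contains $\hull\Lambda(W_I)$ and lies within bounded distance of it.

It remains to see that the boundary of $W_IC_I$ lies in that hull. If $|I|=3$ we take the boundary within the plane spanned by $I$. It is a possibly empty union of axes of products of two reflections in ultraparallel mirrors, so the claim holds. In general the boundary is a union of translates of sets $C_J$ with $|J|=3$, and the claim follows.
\end{proof}

In particular $W$ is convex cocompact. The hull $\conv(S)$ is an octahedron. Its faces are the top $a_0a_1a_2$, the bottom $b_0b_1b_2$, and the six triangles $a_ka_{k+1}b_k$ and $a_{k+1}b_kb_{k+1}$. The last two are faces of the tetrahedron
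\[
 T_k=\conv(I_k),\qquad I_k=\{a_k,a_{k+1},b_k,b_{k+1}\},
\]
and we call them its \df{outer} faces. Its two \df{inner} faces meet along $a_kb_{k+1}$. Sch\"onhardt's polyhedron is what remains of the octahedron when the three $T_k$ are removed.

\begin{lem}\label{lem:separated}
The group $W$ is separated. Up to the action of $W$, there are five components of $\Omega(W)$. Two are round discs stabilised by $(9,9,9)$-triangle groups. The others are components $\Delta_k$ of the quasi-Fuchsian reflection groups $W_{I_k}$, and $\partial V(\Delta_k)$ is the $W_{I_k}$-orbit of the parts of the inner faces of $T_k$ lying in $\Pi$.
\end{lem}
\begin{proof}
The short edges span positive definite planes, so they miss $\HH^3$. By Lemma~\ref{lem:hull}, the boundary of $\hull\Lambda(W)$ therefore meets $\Pi$ in five disjoint pieces: the top, the bottom, and three pairs of outer faces. By \eqref{eq:miss}, the boundary component containing a piece is its orbit under the reflections corresponding to its vertices. The top and bottom give planes, and the corresponding sets $V(\Delta)$ are the half-spaces beyond them.

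Similarly, $\hull\Lambda(W_{I_k})$ has exactly two boundary components, which are the orbits of the outer and of the inner faces. Thus $\Omega(W_{I_k})$ has two invariant components and the group is quasi-Fuchsian. The outer boundary component is also a boundary component of $\hull\Lambda(W)$; let $\Delta_k$ be the domain that it faces. Then $V(\Delta_k)$ is the union of $W_{I_k}C_{I_k}$ with a component of $\HH^3\setminus\hull\Lambda(W)$, and its boundary is as stated.

To prove that $W$ is separated, it now suffices to check that the top, the bottom, and the three $T_k$ are pairwise disjoint within $\Pi$. Each $T_k$ meets the top and bottom only in short edges. The linear functional $h\im w+r\sin(\alpha/2)\zeta$ vanishes on $a_0$ and $b_0$. For $\alpha$ near $\pi/6$ it is positive on $a_1,b_1$ and negative on $a_2,b_2$. So $T_0\cap T_2$ is the short edge $a_0b_0$, and the other pairs follow by symmetry.
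\end{proof}

\subsection{A manifold cover}
Let $R$ be the rotation $w\mapsto\omega w$, which preserves $\Pi$, and let $\Gamma$ be the orientation-preserving half of $W\rtimes\langle R\rangle$. Write $A$ and $B$ for the reflections in $a_0^\perp$ and $b_0^\perp$. Then
\[
 W\rtimes\langle R\rangle=\langle A,B,R: A^2,\,B^2,\,R^3,\,(AB)^9,\,(ARAR^{-1})^9,\,(BRBR^{-1})^9\rangle .
\]
With $x=R$, $y=ARA$, and $z=AB$, we obtain
\begin{equation}\label{eq:presentation}
 \Gamma=\langle x,y,z: x^3,\ y^3,\ z^9,\ (yx^{-1})^9,\ (z^{-1}yzx^{-1})^9\rangle .
\end{equation}
No three mirrors have a common point, so the axis of $R$ misses the mirrors. From the stabilisers of points of $\Pi$ we see that every torsion element of $\Gamma$ is conjugate to a power of one of the five elements $x$, $y$, $z$, $yx^{-1}$, $z^{-1}yzx^{-1}$.

The rotation $R$ permutes the three domains $\Delta_k$. The stabiliser of $\Delta_0$ in $\Gamma$ is the orientation-preserving half $H$ of $W_{I_0}$, and
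\[
 \Sigma=\partial V(\Delta_0)/H
\]
is a sphere with four cone points of order $9$. It is bent along the simple closed curve $\gamma$ covered by the line $a_0b_1$. This curve is represented by
\[
 A\cdot RBR^{-1}=yzx^{-1},
\]
which has trace $\pm2p$. Call a simple closed curve on $\Sigma$ \df{admissible} if it divides the cone points into the same two pairs as $\gamma$.

\begin{lem}\label{lem:cover}
There is a torsion-free subgroup $\Gamma'\le\Gamma$ of index $9$ such that every admissible curve has connected preimage in the concave core of $\Gamma'$.
\end{lem}
\begin{proof}
Let $P$ be the group of permutations of $(\Z/3)^2$ of the form
\[
 (j,k)\mapsto(j+e,\;k+v_j),\qquad e,v_0,v_1,v_2\in\Z/3 .
\]
The rule $\phi=(e,\,v_0+v_1+v_2)$ defines a homomorphism $P\to(\Z/3)^2$. If $e\ne0$, the cube of the permutation adds $v_0+v_1+v_2$ to $k$. Hence the permutation is a $9$-cycle whenever both coordinates of $\phi$ are non-zero.

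Let $x$ act with $e=1$ and $v=0$, let $y$ act with $e=0$ and $v=(1,1,-1)$, and let $z$ act as $yx^{-1}$. Then $x$ and $y$ have order $3$ and no fixed points. Also
\[
 \phi(z)=\phi(yx^{-1})=\phi(z^{-1}yzx^{-1})=(-1,1),
\]
so these three elements act as $9$-cycles. By \eqref{eq:presentation} we have defined a transitive action of $\Gamma$, in which no non-trivial torsion element has a fixed point. Let $\Gamma'$ be the stabiliser of a point.

An admissible curve has the same image as $\gamma^{\pm1}$ in the abelianisation of $H$. Since $\phi(yzx^{-1})=(1,-1)$, it acts as a $9$-cycle, and so its preimage is connected.
\end{proof}

Let $N$ be the concave core of $\Gamma'$ at $s=0$. It is a compact orientable manifold, and we define $M$ to be its double. For an admissible curve $\lambda$, let $K_\lambda\subset\partial N\subset M$ be the preimage of $\lambda$. This is a knot by Lemma~\ref{lem:cover}. It is null-homologous because it bounds the preimage of one side of $\lambda$.

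\section{Bending laminations and cone manifolds}\label{sec:bending}

\subsection{Complex deformations}
The matrices of $x$, $y$, and $z$ depend real-analytically on $s$. They therefore extend to a holomorphic family of representations $\rho_s:\Gamma\to\PSL(2,\C)$, for $s$ in a disc $U\subset\C$ about $0$. We will shrink $U$ when necessary. We need two standard results.
\begin{enumerate}
\item[(S)] A representation sufficiently close to the inclusion of a convex cocompact Kleinian group is conjugate to it by a quasiconformal map, with dilatation tending to $1$ as the representations converge (Marden~\cite{marden}). An $L$-quasiconformal conjugacy extends to an equivariant $L^{3/2}$-bilipschitz diffeomorphism of $\HH^3$~\cite[Corollary~B.23]{mcmullen}.
\item[(C)] In a holomorphic family of quasi-Fuchsian groups, the bending measured lamination on each side of the convex core varies continuously (Keen and Series~\cite{ks95}). For groups with torsion, this is applied to a torsion-free subgroup of finite index.
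\end{enumerate}
Let $F_s$ be the bilipschitz conjugacy from $\rho_0$ to $\rho_s$ given by (S), extended to $\hat\C$.

\begin{lem}\label{lem:open}
The group $\rho_s(\Gamma)$ is separated for all complex $s$ near $0$.
\end{lem}
\begin{proof}
At $s=0$ the surfaces $\partial V(\Delta)$ form a locally finite invariant family of disjoint closed subsets of $\hull\Lambda(W)$. By cocompactness there is $d>0$ such that distinct sets $V(\Delta)$ are more than $2d$ apart.

We claim that if $F$ is a homeomorphism of $\HH^3$ with bilipschitz constant sufficiently close to $1$, then $F^{-1}(\hull F(E))$ lies within distance $d$ of $\hull(E)$ for every closed $E\subset\hat\C$. Otherwise there are counterexamples $F_n,E_n$ with constants tending to $1$. Compose with isometries so that the offending point is the origin and is fixed by $F_n$. Along a subsequence, $F_n$ converges to an isometry uniformly on the closed ball, and $E_n$ converges in the Hausdorff topology. Convex hulls in the Klein model vary continuously, so the distance from the origin to $\hull(E_n)$ tends to $0$. This contradiction proves the claim.

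For $s$ near $0$, a common point of $V(F_s\Delta)$ and $V(F_s\Delta')$ would thus give a point within $d$ of both $V(\Delta)$ and $V(\Delta')$. Hence $\Delta=\Delta'$.
\end{proof}

Let $N_s$ be the concave core of $\rho_s(\Gamma')$. It is the complement of a boundary collar in the Kleinian manifold, so $F_s$ identifies it with $N$ up to isotopy. The boundary components coming from the top and bottom remain totally geodesic, because triangle groups are rigid. The rest of the boundary covers the pleated surface $\partial V(F_s\Delta_0)/\rho_s(H)$, which we identify with $\Sigma$. Write
\[
 \mu(s)\in\ML(\Sigma)
\]
for its bending lamination. By (C) the map $\mu$ is continuous, and we may assume that it does not vanish on $U$.

\begin{lem}\label{lem:double}
Suppose that $\mu(s)=w\lambda$, where $\lambda$ is admissible and $w>0$. Then the double of $N_s$ is a hyperbolic cone structure on $(M,K_\lambda)$ with angle $2\pi+2w$. The length of $K_\lambda$ is nine times the translation length of $\rho_s(\lambda)$.
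\end{lem}
\begin{proof}
The boundary of $N_s$ is totally geodesic away from the closed geodesic $K_\lambda$, which covers $\lambda$ nine times. The convex set $V(F_s\Delta_0)$ has dihedral angle $\pi-w$ along the lifts of this geodesic, so $N_s$ has dihedral angle $\pi+w$.
\end{proof}

For fixed $\lambda$ these structures depend continuously on $s$, since the groups and their convex hulls do. The next lemma is a version of the local pleating theorem of Keen and Series~\cite{ks04}. We include the argument because $\Sigma$ has cone points.

\begin{lem}\label{lem:pleating}
For an essential simple closed curve $\lambda$ on $\Sigma$, the set
\[
 Z_\lambda=\{s\in U:\mu(s)\text{ is a multiple of }\lambda\}
\]
is an open and closed subset of $\{s\in U:\tr\rho_s(\lambda)\in\R\}$.
\end{lem}
\begin{proof}
It is closed by continuity of $\mu$. The two sides of $\lambda$ carry subgroups $\Phi_1,\Phi_2\le H$, each generated by two rotations of order $9$ with product $\lambda^{\pm1}$. Let $\Delta^*_s$ be the complement of the closure of $F_s\Delta_0$.

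Suppose that $s\in Z_\lambda$. Each $\rho_s(\Phi_j)$ preserves a flat piece of $\partial V(F_s\Delta_0)$, and so preserves the open round disc $D_j\subset\Delta_s^*$ cut off by the plane of that piece. In particular $\tr\rho_s(\lambda)$ is real. The flat piece is the convex hull of the limit set $\Lambda_j$ of $\rho_s(\Phi_j)$. Hence $\overline{D_j}\setminus\Lambda_j\subset\Delta_s^*$. The convex cocompact Fuchsian group $\rho_s(\Phi_j)$ has a compact fundamental set in $\overline{D_j}\setminus\Lambda_j$.

Now let $s'$ be near $s$, with $\tr\rho_{s'}(\lambda)$ real. The two generators of $\rho_{s'}(\Phi_j)$ and their product have real traces. So this group is again Fuchsian, and it preserves a disc $D_j'$ near $D_j$. It has a compact fundamental set near the previous one. Since limit sets move continuously, that set lies in $\Delta_{s'}^*$, and therefore $D_j'\subset\Delta_{s'}^*$.

It follows that the convex hull of the limit set of $\rho_{s'}(\Phi_j)$ lies in $\partial V(F_{s'}\Delta_0)$. These two flat pieces and their translates meet in pairs along the lifts of $\lambda$. They form a complete surface without boundary, which must be all of $\partial V(F_{s'}\Delta_0)$. Thus $s'\in Z_\lambda$.
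\end{proof}

\subsection{An explicit critical point}
By \eqref{eq:pq}, the trace of $\gamma$ has a simple critical point at $s=0$. It is real precisely when $s$ is real or purely imaginary. We compute the bending along both axes.

\begin{lem}\label{lem:cross}
After shrinking $U$, we have $Z_\gamma=U\cap(\R\cup i\R)$. On this set $\mu(s)=(\re\beta(s))\gamma$, where $\beta$ is holomorphic, is real on the real axis, and satisfies
\[
 \beta(0)>0,\qquad\beta'(0)>0,\qquad\beta''(0)<0 .
\]
\end{lem}
\begin{proof}
The description of $Z_\gamma$ follows from Lemma~\ref{lem:pleating}, since $0\in Z_\gamma$.

For real $s$, the bending angle $\beta(s)$ is the exterior dihedral angle of $T_0$ along $a_0b_1$. By \eqref{eq:gram}, both $a_1$ and $b_0$ project to $c(a_0+b_1)/(p-1)$ in the span of $a_0$ and $b_1$. This vector has squared norm $-2c^2/(p-1)$. Their components orthogonal to that span thus have squared norm $1+2c^2/(p-1)$ and inner product $-q+2c^2/(p-1)$. The angle between these components is $\pi-\beta$, and so
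\begin{equation}\label{eq:beta}
 \cos^2\frac{\beta}{2}=\frac{(p-1)(q+1)}{2(p-1+2c^2)} .
\end{equation}
At $s=0$ we have
\[
 c\approx0.93969,\quad\kappa\approx2.23976,\quad p\approx3.17946,\quad
 q\approx2.05957,\quad\cos^2(\beta/2)\approx0.84504 .
\]
Hence \eqref{eq:beta} extends $\beta$ holomorphically to a neighbourhood of $0$.

Let $f$ be the logarithm of either side of \eqref{eq:beta}. At $s=0$ we have $p'=0$, $p''=-\kappa$, $q'=-\sqrt3\kappa/2$, and $q''=-\kappa/2$. Differentiating the right side there gives
\begin{align*}
 f'&=-\frac{\sqrt3\,\kappa}{2(q+1)}\approx-0.634,\\
 f''&=-\frac{\kappa}{p-1}+\frac{\kappa}{p-1+2c^2}-\frac{\kappa}{2(q+1)}-(f')^2\approx-1.228 .
\end{align*}
Differentiating the left side gives
\[
 -\beta'\tan\frac\beta2=f'<0,\qquad
 -\beta''\tan\frac\beta2=f''+\frac{(f')^2}{2\sin^2(\beta/2)}\approx-1.228+1.297>0 .
\]
This proves the inequalities.

It remains to find the bending for imaginary $s$. The rotations $z$ and $yx^{-1}$ correspond to cone points on opposite sides of $\gamma$. Take the common perpendiculars from the axis of $\rho_s(\gamma)$ to their axes, and let $\tau(s)$ be the complex distance between these perpendiculars along the axis of $\rho_s(\gamma)$. This is holomorphic in $s$. When $s\in Z_\gamma$, the perpendiculars lie in the two flat pieces adjacent to that axis. So, with a suitable orientation, the bending angle is $\pi-\im\tau(s)$. For real $s$, both perpendiculars lie in the mirror $a_0^\perp$ and hence have the same foot, which gives $\tau(s)=i(\pi-\beta(s))$. This identity persists for complex $s$, so the bending angle on $Z_\gamma$ is $\re\beta(s)$.
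\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
As for the four-punctured sphere, $\ML(\Sigma)$ is identified with $\R^2/\{\pm1\}$. Essential simple closed curves correspond to primitive integer vectors, and the admissible ones are those congruent to $\gamma$ modulo $2$. Their projective classes are dense in the circle of projective laminations. We write $[\nu]$ for the projective class of $\nu$, and we scale the Euclidean norm so that $\|\gamma\|=1$. Put $\beta_0=\beta(0)$.

\stephead{Step 1: a quadrant}
By Lemma~\ref{lem:cross},
\[
 \beta(\eta)=\beta_0+\beta'(0)\eta+O(\eta^2),\qquad
 \re\beta(i\eta)=\beta_0-\tfrac12\beta''(0)\eta^2+O(\eta^4),
\]
and both exceed $\beta_0$ for small $\eta>0$. Fix such an $\eta$, small enough that
\[
 Q=\{s:|s|\le\eta,\ \re s\ge0,\ \im s\ge0\}
\]
lies in $U$. Choose $\delta>0$ so that both numbers exceed $\beta_0+2\delta$.

Let $E$ be the circular side of $Q$. The only points of $E$ at which $[\mu(s)]=[\gamma]$ are its endpoints. The compact set $\{s\in E:\|\mu(s)\|\le\beta_0+2\delta\}$ contains neither of them. Hence there is a neighbourhood $\mathcal J$ of $[\gamma]$ such that
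\begin{equation}\label{eq:high}
 \|\mu(s)\|>\beta_0+2\delta\quad\text{whenever }s\in E\text{ and }[\mu(s)]\in\mathcal J .
\end{equation}

Next take a segment $\sigma$ from $0$ into the interior of $Q$, so short that
\begin{equation}\label{eq:low}
 \|\mu(s)\|<\beta_0+\delta\quad\text{and}\quad[\mu(s)]\in\mathcal J\quad\text{for all }s\in\sigma .
\end{equation}
The continuous function $[\mu]$ equals $[\gamma]$ at $0$ and nowhere else on $\sigma$. Its image therefore contains an open interval $\mathcal I\subset\mathcal J\setminus\{[\gamma]\}$.

\stephead{Step 2: choosing the knot}
Choose an admissible vector $v$ with $[v]\in\mathcal I$, and complete it to a basis $v,v'$ of $\Z^2$. The vectors
\[
 \lambda_n=(2n+1)v+2v'
\]
are primitive and admissible, and $[\lambda_n]\in\mathcal I$ for large $n$. Their norms tend to infinity, and the ratios of consecutive norms tend to $1$. So there is $\epsilon>0$ such that for every $w\in(0,\epsilon/2)$ some admissible curve $\lambda$ satisfies
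\begin{equation}\label{eq:between}
 [\lambda]\in\mathcal I\quad\text{and}\quad\beta_0+\delta<w\|\lambda\|<\beta_0+2\delta .
\end{equation}
Given $\theta\in(2\pi,2\pi+\epsilon)$, put $w=(\theta-2\pi)/2$, choose such a $\lambda$, and let $K=K_\lambda$.

For $s\in Z_\lambda$ write $\mu(s)=m(s)\lambda$, so that $m$ is positive and continuous. By the choice of $\mathcal I$ there is a point $s_*\in\sigma\cap Z_\lambda$, which lies in the interior of $Q$. Combining \eqref{eq:high}, \eqref{eq:low}, and \eqref{eq:between}, we get
\begin{equation}\label{eq:weights}
 m(s_*)<w,\qquad\text{while}\qquad m(s)>w\ \text{ for all }s\in E\cap Z_\lambda .
\end{equation}
The set $Z_\lambda$ misses the two straight sides of $Q$, because they lie in $Z_\gamma$.

\stephead{Step 3: following the trace}
Let $\chi(s)=\tr\rho_s(\lambda)$, with the sign chosen so that $\chi(s_*)>2$. This holomorphic function is not constant. If it were, Lemma~\ref{lem:pleating} would give $Z_\lambda=U$, whereas $0\notin Z_\lambda$.

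The locus where $\chi$ is real is therefore a graph whose vertices are critical points of $\chi$, with only finitely many vertices in $Q$. Along each edge $\chi$ is strictly monotone. In a suitable local coordinate $\chi$ is a constant plus a power, so from every point of the locus there issue an arc on which $\chi$ increases and an arc on which it decreases.

Starting at $s_*$, follow the locus in a direction of increasing $\chi$. This path can be continued for as long as it stays in the interior of $Q$. Since $\chi$ is bounded on $Q$, it reaches $\partial Q$. By Lemma~\ref{lem:pleating} it stays in $Z_\lambda$, so it reaches $\partial Q$ at a point of $E$. By \eqref{eq:weights} there is a first point on it at which $m=w$, and we stop there. Now do the same from $s_*$ in a direction of decreasing $\chi$. Joining the two paths gives a path $(s_t)_{t\in[0,1]}$ in $Z_\lambda$, along which $\chi$ is strictly increasing, with
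\[
 m(s_0)=m(s_1)=w\qquad\text{and}\qquad 0<m(s_t)<w\ \text{ for }t\in(0,1).
\]

\stephead{Step 4: doubling}
Let $g_t$ be the double of $N_{s_t}$. By Lemma~\ref{lem:double}, this is a continuous path of hyperbolic cone structures on $(M,K)$ with angles $2\pi+2m(s_t)$. The angle equals $\theta$ at the two ends and lies in $(2\pi,\theta)$ between them. The element $\rho_{s_t}(\lambda)$ is always loxodromic, so $\chi(s_t)>2$ throughout. The length of $K$ is
\[
 18\operatorname{arccosh}\bigl(\chi(s_t)/2\bigr),
\]
which is strictly increasing in $t$. An isometry between two of these structures would preserve the singular locus and its length, so no two are isometric. \qed

\begin{rem}
A non-Fuchsian convex cocompact manifold is determined by the bending lamination of its convex core. This is due to Bonahon and Otal~\cite{bonahonotal} for weighted multicurves and to Dular and Schlenker~\cite{dularschlenker} in general. The manifolds $N_{s_0}$ and $N_{s_1}$ show that the corresponding statement for concave cores is false, even when the lamination is a single curve of arbitrarily small weight.
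\end{rem}

\end{document}
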